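\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\SL{{\rm SL}}
\def\ep{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\pfrac}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Quadratic Weyl Sums over Short Intervals of Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that quadratic Weyl sums, and the associated Kloosterman sums of half-integral weight, cancel with a power saving as the modulus runs over any interval $(x,x+x^{3/7+\ep}]$.
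Spectral theory gives this for intervals of length $x^{2/3+\ep}$, and the Linnik--Selberg conjecture would give it for length $x^{1/2+\ep}$.
We prove the estimate in a form that is uniform in the discriminant and the frequency, and we use it to count CM points in thin horizontal strips.
\end{abstract}

\maketitle

\section{Introduction}

The distribution of the roots of the congruence $\nu^2+1\equiv 0\pmod c$ is governed by the Weyl sums
\[
 \rho_m(c)=\sum_{\substack{\nu\bmod c\\ \nu^2\equiv -1\,(c)}} e\pfrac{m\nu}{c},\qquad e(z)=e^{2\pi i z}.
\]
Such a sum has only $O(c^\ep)$ terms, so any substantial cancellation must come from varying the modulus.
The same sums, for general discriminants, appear in the exact formulas for traces of singular moduli \cite{duke06,AD}.
Identities of Sali\'e and Kohnen turn them into Kloosterman sums of half-integral weight.

In 1963 Hooley \cite{hooley63} showed that $\sum_{c\le x}\rho_m(c)\ll x^{3/4+\ep}$ for fixed $m\neq 0$.
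In the 1980s Bykovskii \cite{bykovskii} and Hejhal \cite{hejhal} used the spectral theory of automorphic forms to obtain
\begin{equation}\label{eq:bykovskii}
 \sum_{c\le x}\rho_m(c)\ll x^{\frac23+\ep}.
\end{equation}
In terms of Kloosterman sums this is Kuznetsov's exponent $\frac16$ \cite{kuznetsov}.
The Linnik--Selberg conjecture (see \cite{ST}) predicts that $\frac23$ can be replaced by $\frac12$.
Later work has dealt with prime moduli \cite{DFI95,toth} and with uniformity in the discriminant \cite{DFI12,AD-real,AD,GM}.

The exponent in \eqref{eq:bykovskii} is determined by short ranges of moduli.
For a smoothed sum over an interval of length $H$ near $x$, the spectral bound is $x^{1+\ep}H^{-1/2}$, which is worse than trivial once $H\le x^{2/3}$.
One can hope to gain a power of $\log x$ by taking absolute values, as Hooley \cite{hooley64} did for long ranges.
Sono \cite{sono} recently carried this out in short intervals for the classical Kloosterman sums.
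Such arguments do not see changes of sign, and we know of no published power saving for $H\le x^{2/3}$.
Even the Linnik--Selberg conjecture would give one only for $H>x^{1/2}$.

We will show that the square-root threshold can be passed unconditionally.
A special case of Theorem~\ref{thm:weyl} below is that for every $\ep>0$ there is a $\delta>0$ such that
\begin{equation}\label{eq:example}
 \sum_{x<c\le x+H}\rho_m(c)\ll Hx^{-\delta}\qquad\text{whenever }\ x^{\frac37+\ep}\le H\le x\ \text{ and }\ 1\le m\le x.
\end{equation}
For example, the fractions $\nu/c$ with $c$ between two consecutive squares $n^2$ and $(n+1)^2$ are equidistributed modulo one, with discrepancy $O(n^{-\delta})$.

The general results cover every nonsquare discriminant, of either sign.
The frequency may be as large as any fixed power of $x$, and the terms may be twisted by an arbitrary polynomial phase.
The proofs make no use of automorphic forms.

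\section{Statement of Results}

Let $D=dd'$ be a nonsquare discriminant, where $d$ is a fundamental discriminant (possibly $1$) and $d'$ is a discriminant.
For an integral binary quadratic form $Q$ of discriminant $D$, let $\chi_d(Q)=\pfrac dn$, where $n$ is any integer prime to $d$ that is represented by $Q$.
If there is no such $n$, let $\chi_d(Q)=0$.
In the notation of Andersen and Duke \cite{AD}, the quadratic Weyl sums are
\[
 T_m(d,d';c)=\sum_{\substack{b\bmod c\\ b^2\equiv D\,(c)}}\chi_d\left(\left[\tfrac c4,b,\tfrac{b^2-D}{c}\right]\right)e\pfrac{2mb}{c},\qquad 4\mid c.
\]
In particular $T_m(1,-4;4c)=2\rho_m(c)$.

\begin{theorem}\label{thm:weyl}
Given $\ep>0$ and integers $A,k\ge1$, there is a $\delta>0$ with the following property.
Suppose that $x\geq 1$, that $1\le m\le x^A$, and that
\begin{equation}\label{eq:range}
 \left(x^{\frac37}|D|^{\frac17}+x^{\frac13}|D|^{\frac13}\right)x^\ep\le H\le x.
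\end{equation}
Then for every real polynomial $F$ of degree at most $k$ we have
\[
 \sum_{\substack{x<c\le x+H\\ 4\mid c}}T_m(d,d';c)\,e(F(c))\ll Hx^{-\delta}.
\]
The implied constant depends only on $\ep$, $A$, and $k$.
\end{theorem}

The same estimate holds for the Kloosterman sums attached to Kohnen's plus space,
\[
 S_{\frac12}^+(m,n;c)=e\left(-\tfrac18\right)\sum_{\substack{a\bmod c\\ (a,c)=1}}\pfrac ca\epsilon_a\,e\pfrac{m\bar a+na}{c}\times
 \begin{cases}1&\text{if }c\equiv0\pmod 8,\\ 2&\text{if }c\equiv 4\pmod 8.\end{cases}
\]
Here $a\bar a\equiv1\pmod c$, and $\epsilon_a$ is $1$ for $a\equiv1\pmod4$ and $i$ for $a\equiv3\pmod 4$.

\begin{theorem}\label{thm:kloosterman}
Under the hypotheses of Theorem~\ref{thm:weyl} we have, for some $\delta=\delta(\ep,A,k)>0$,
\[
 \sum_{\substack{x<c\le x+H\\ 4\mid c}}\frac{S^+_{\frac12}(d',m^2d;c)}{\sqrt c}\,e(F(c))\ll Hx^{-\delta}.
\]
\end{theorem}

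\begin{remark}
For $D<0$ and $F=0$, Theorem~3.1 of \cite{AD} gives a power saving when
\[
 H\ge\left(x^{\frac23}+x^{\frac12}|D|^{\frac29}m^{\frac13(1+\theta)}\right)x^\ep,
\]
where $\theta$ is an exponent toward the Ramanujan conjecture.
The range \eqref{eq:range} is wider whenever $|D|<x^{3/2}$, and it does not shrink as $m$ grows.
On the other hand, our $\delta$ is very small, so for long intervals the spectral bounds are much stronger than ours.
We do not approach the Linnik--Selberg conjecture itself, and the method does not apply in integral weight.
\end{remark}

Now let $D<0$.
Each positive definite form $Q=[a,b,c]$ of discriminant $D$, primitive or not, gives a CM point $z_Q=(-b+\sqrt D)/2a$.
Let $h(D)$ be the Hurwitz class number and let $\vol$ denote hyperbolic area.
The CM points are equidistributed on the modular surface by Duke's theorem \cite{duke88}.
The next result counts them in very thin rectangles near the real axis.

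\begin{corollary}\label{cor}
Let $\ep>0$ and $0<Y\le1$, and put $x=|D|^{1/2}/Y$.
Suppose that
\[
 \left(Y^{\frac47}|D|^{-\frac17}+Y^{\frac23}\right)x^\ep\le\eta\le1.
\]
Let $\mathcal R=I\times[Y,(1+\eta)Y)$, where $I\subseteq[-\frac12,\frac12)$ is an interval.
Then, for some $\delta=\delta(\ep)>0$,
\[
 \#\{Q: z_Q\in\mathcal R\}=\tfrac3\pi h(D)\vol(\mathcal R)+O\left(\eta x^{1-\delta}\right).
\]
\end{corollary}

By Siegel's theorem the main term is $|I|\,\eta\,x^{1+o(1)}$.

The proof of Theorem~\ref{thm:weyl} starts as in \cite{hooley63}.
The roots correspond to lattice points $P$ in a thin annulus.
Along a line of lattice points with direction $v$, the summand is a Kloosterman fraction whose modulus is $\det(P,v)$.
These lines are too short for completion of the sum to help.
However, if the modulus is a product of small factors, then the $q$-analogue of van der Corput's method applies.
This method is due to Heath-Brown \cite{HB78} and Graham and Ringrose \cite{GR}, and Heath-Brown \cite{HB01} used it for short Kloosterman sums in his work on a cubic congruence.

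The main point is that we are free to choose $v$.
We show that almost every $P$ lies on the expected number of lines with factorable modulus, so that all other lines can be ignored.
A similar freedom in the choice of moduli underlies Jutila's circle method \cite{jutila}.
Cutting a curve into arcs, each with its own lattice basis, is familiar from the circle problem \cite{IM}.
To find the factorable moduli we use Dirichlet polynomials, in the manner of Balog \cite{balog} and Heath-Brown \cite{HB18}, together with a spacing lemma of Fouvry and Iwaniec \cite{FI}.
This step produces the first term in \eqref{eq:range}.
The second term is needed for the annulus to contain long lines at all.

\section{From quadratic Weyl sums to Kloosterman fractions}\label{sec:fractions}

In this section and in Section~\ref{sec:proof}, implied constants may depend on $\ep$, $A$, and $k$, and the value of $\delta>0$ may change from line to line.
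We write $X\lessapprox X'$ if $X\ll_{\ep'}x^{\ep'}X'$ for every $\ep'>0$.
Since \eqref{eq:range} forces $|D|\le x^2$, we may assume that $x$ is large.

Let $\cQ$ be a set of representatives for the $\SL_2(\Z)$-classes of integral forms of discriminant $D$.
We include imprimitive forms, and for $D<0$ we take only positive definite forms.
For $Q\in\cQ$ let $\Gamma_Q$ be the stabilizer of $Q$ in $\SL_2(\Z)$, and write
\[
 B(P,P')=Q(P+P')-Q(P)-Q(P'),\qquad P\wedge P'=\det(P,P').
\]
If $P\in\Z^2$ is primitive, choose $P'\in\Z^2$ with $P\wedge P'=1$.
In the basis $P,P'$ the form $Q$ becomes $[a,b,*]$, where $a=Q(P)$ and $b=B(P,P')$.
For fixed $a$ this is Gauss's bijection between the pairs $(Q,P)$, with $P$ taken modulo $\Gamma_Q$, and the residues $b\bmod 2a$ with $b^2\equiv D\pmod{4a}$.
Put $g(P)=e(mb/2a)$, and put $g(P)=0$ if $P$ is not primitive.
Then
\begin{equation}\label{eq:gauss}
 T_m(d,d';4a)=2\sum_{Q\in\cQ}\chi_d(Q)\sum_{\substack{P\in\Gamma_Q\backslash\Z^2\\ Q(P)=a}}g(P).
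\end{equation}

Let $\varrho(n)$ be the number of pairs $(Q,P)$ with $P\in\Gamma_Q\backslash\Z^2$, primitive or not, and $|Q(P)|=n$.
The number of square roots of $D$ modulo a prime power $p^j$ is at most $4f$, where $f^2$ is the largest square dividing $(D,p^j)$.
Hence the bijection gives
\begin{equation}\label{eq:varrho}
 \varrho(n)\lessapprox\sum_{f^2\mid(n,D)}f\qquad\text{for }1\le n\ll x.
\end{equation}

In Section~\ref{sec:proof} we will prove the following estimate, in which no cancellation between classes is used.

\begin{theorem}\label{thm:classes}
Let $m$ and $F$ be as in Theorem~\ref{thm:weyl}, and suppose that
\begin{equation}\label{eq:range2}
 \left(x^{\frac37}|D|^{\frac17}+x^{\frac13}|D|^{\frac13}\right)x^\ep\le H\le x^{1-\ep}.
\end{equation}
Then
\[
 \sum_{Q\in\cQ}\Bigg|\sum_{\substack{P\in\Gamma_Q\backslash\Z^2\\ x<Q(P)\le x+H}}g(P)\,e\big(F(Q(P))\big)\Bigg|\ll Hx^{-\delta}.
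\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
Write $c=4a$ and cut the range of $a$ into $\lceil x^{\ep/2}\rceil$ intervals of equal length.
Each of them satisfies the hypotheses of Theorem~\ref{thm:classes}, with $\ep/3$ and $A+1$ in place of $\ep$ and $A$.
Now apply \eqref{eq:gauss}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kloosterman}]
Kohnen's identity \cite{kohnen} (see also \cite[Proposition~1]{DIT}) states that
\[
 T_m(d,d';c)=\sum_{n\mid(m,\frac c4)}\pfrac dn\sqrt{\frac{2n}{c}}\,S^+_{\frac12}\Big(d',\frac{m^2}{n^2}d;\frac cn\Big).
\]
By M\"obius inversion, the sum in Theorem~\ref{thm:kloosterman} equals
\[
 \frac1{\sqrt2}\sum_{n\mid m}\mu(n)\pfrac dn\sum_{\substack{x/n<c\le(x+H)/n\\ 4\mid c}}T_{m/n}(d,d';c)\,e(F(nc)).
\]
If $n\le x^{\ep/2}$, then Theorem~\ref{thm:weyl} applies to the inner sum, with $\ep/2$ and $2A$ in place of $\ep$ and $A$.
If $n>x^{\ep/2}$, then by \eqref{eq:gauss} and \eqref{eq:varrho} the inner sum is
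\[
 \lessapprox\sum_{f^2\mid D}f\Big(\frac{H}{nf^2}+1\Big)\lessapprox Hx^{-\frac\ep2}+|D|^{\frac12}.
\]
Here $|D|^{1/2}\le(x|D|)^{1/3}\le Hx^{-\ep}$.
The theorem follows, since $m$ has $\lessapprox1$ divisors.
\end{proof}

To prove Theorem~\ref{thm:classes} we restrict $g$ to lines.
The following is the identity used by Hooley, written for an arbitrary direction.

\begin{lemma}\label{lem:line}
Let $v,v^*\in\Z^2$ with $v^*\wedge v=1$.
Let $P=qv^*+tv$ with $q\ge1$ and $t$ integers, so that $P\wedge v=q$.
Then $g(P)=0$ unless $(t,q)=1$, in which case
\[
 g(P)=e\Big(-\frac{m\bar t}{q}+\frac{mB(P,v)}{2q\,Q(P)}\Big),\qquad t\bar t\equiv1\pmod q.
\]
\end{lemma}

\begin{proof}
The vector $P$ is primitive exactly when $(t,q)=1$.
In that case write $v=yP+qP'$ with $y\in\Z$.
Since $P\equiv tv\pmod q$ and $v$ is primitive, we have $yt\equiv1\pmod q$.
Also $B(P,v)=2ay+qb$, so that $b/2a=-y/q+B(P,v)/2aq$.
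\end{proof}

The resulting sums are estimated by the next lemma.
It is a standard application of the $q$-analogue of van der Corput's method, and we give the proof in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:vdc}
Fix integers $r,k\ge1$ and a constant $C\ge2$.
Let $M\geq 2$ and $N\ge M^3$.
Suppose that $q=pq_1\cdots q_r$, where the factors are pairwise coprime and at most $CM$, and where $p>M$ is a prime not dividing the integer $m$.
If $I$ is an interval of length at most $CN$ and $F$ is a real polynomial of degree at most $k$, then
\[
 \sum_{\substack{t\in I\\ (t,q)=1}}e\Big(\frac{m\bar t}{q}+F(t)\Big)\ll_{r,k,C}NM^{-2^{-r-k-1}}.
\]
\end{lemma}

\section{Factorable integers near square roots}\label{sec:factorable}

The moduli of our lines will lie close to numbers of the form $\lambda\sqrt n$.
In this section we construct a weight that is supported on factorable integers and has mean value one near almost all such numbers.

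Fix an integer $r\ge1$ and a constant $C\ge2$, on which implied constants may depend.
Let $M$ be large, and put $S=M^{r+1}$ and $\cL=(\log M)^r$.
Let $\alpha_r(\ell)$ be the number of ways to write $\ell$ as an ordered product of $r$ primes from $(M,2M]$.
Define
\[
 \kappa=\sum_\ell\frac{\alpha_r(\ell)}{\ell},\qquad w(q)=\frac1\kappa\sum_{\ell\mid q}\alpha_r(\ell),\qquad u(q)=w(q)-1.
\]
By Chebyshev's estimate $\kappa\gg\cL^{-1}$.
An integer $q\asymp S$ has $O(1)$ prime factors larger than $M$, so $w(q)\ll\cL$ for such $q$.
If in addition $w(q)\neq0$, then
\begin{equation}\label{eq:factor}
 q=p_1\cdots p_r\nu\qquad\text{with primes }p_i\in(M,2M]\text{ and }\nu\asymp M.
\end{equation}
Given parameters $J$, $K$, $L$, we measure the size of $u$ on short progressions near $y$ by
\[
 \Theta(y)=\frac1{LJ}\sum_{|q-y|\le CL}\ \sum_{|j|\le CJ}\Bigg|\frac1K\sum_{t=1}^Ku(q+tj)\Bigg|.
\]

\begin{proposition}\label{prop:theta}
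There is a $\gamma=\gamma(r)\in(0,\frac1{10}]$ such that the following holds with $K=\lfloor M^\gamma\rfloor$.
Suppose that
\begin{equation}\label{eq:conditions}
 J\ge M^3,\qquad MJ\le L\le S/M,\qquad 1\le V\le M^C,\qquad VJ^2\ge M^4S,
\end{equation}
and let $\lambda=S/\sqrt V$. Then
\[
 \sum_{V/C\le n\le CV}\Theta(\lambda\sqrt n)\ll VK^{-\frac13}.
\]
\end{proposition}

We first treat smoothed sums over a single residue class.
Fix a smooth function $\psi\ge0$ supported in $[-1,1]$ with $\int\psi=1$, and let $U=KS/J$.
For $1\le s\le K$ and $b\bmod s$ put
\[
 E(y;b,s)=\frac Uy\sum_{q\equiv b\,(s)}u(q)\,\psi\big(U\log(q/y)\big).
\]

\begin{lemma}\label{lem:E}
If $\gamma$ is small enough in terms of $r$ and \eqref{eq:conditions} holds, then uniformly for $\frac12\le\xi\le2$ we have
\[
 \sum_{V/C\le n\le CV}\big|E(\xi\lambda\sqrt n;b,s)\big|\ll VK^{-3}.
\]
\end{lemma}

\begin{proof}
Let $y=\xi\lambda\sqrt n\asymp S$.
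Every $\ell$ with $\alpha_r(\ell)\ne0$ is prime to $s$, because $s\le M$.
Hence
\[
 \sum_{q\equiv b\,(s)}w(q)\,\psi\big(U\log(q/y)\big)=\frac1\kappa\sum_\ell\alpha_r(\ell)\sum_{\nu\equiv b\bar\ell\,(s)}W\pfrac\nu M\psi\big(U\log(\ell\nu/y)\big).
\]
Here $W$ is a fixed smooth function with compact support in $(0,\infty)$, chosen so that $W(\nu/M)=1$ for all real $\nu$ at which the last factor is nonzero.
Suppose that we replace the inner sum by $s^{-1}$ times the integral over $\nu$.
By the definition of $\kappa$, the right-hand side then becomes
\[
 \frac1s\int_0^\infty\psi\big(U\log(z/y)\big)\,dz=\sum_{q\equiv b\,(s)}\psi\big(U\log(q/y)\big)+O(1).
\]
Subtracting and applying Fourier inversion to $\psi$, we obtain
\begin{equation}\label{eq:mellin}
 E(y;b,s)=\frac1{2\pi\kappa y}\int_{-\infty}^\infty\hat\psi\pfrac\tau Uy^{-i\tau}\sum_\ell\alpha_r(\ell)\,\ell^{i\tau}\Delta(\tau;b\bar\ell)\,d\tau+O(M^{-2}),
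\end{equation}
where $\hat\psi(\tau)=\int\psi(z)e^{-iz\tau}dz$ and
\[
 \Delta(\tau;b)=\sum_{\nu\equiv b\,(s)}W\pfrac\nu M\nu^{i\tau}-\frac1s\int_0^\infty W\pfrac\nu M\nu^{i\tau}\,d\nu.
\]
Let $T=MS/J$.
Then $UM^{1/2}\le T\le S$, so by the rapid decay of $\hat\psi$ we may restrict the integral in \eqref{eq:mellin} to $|\tau|\le T$.

We claim that there is a $\gamma_0=\gamma_0(r)\in(0,\frac12]$ such that
\begin{equation}\label{eq:Delta}
 \Delta(\tau;b)\ll M^{1-\gamma_0}\qquad\text{for }|\tau|\le S\text{ and }s\le M^{\frac1{10}}.
\end{equation}
If $|\tau|\le M^{1/2}$, this holds because $W(\nu/M)\nu^{i\tau}$ has total variation $O(1+|\tau|)$.
If $|\tau|>M^{1/2}$, the integral is $O(M^{1/2})$ by partial integration.
For the sum, put $X=M/s$ and $\nu=b+sz$.
The $j$-th derivative of $\tau\log(b+sz)$ has size $|\tau|X^{-j}$.
For the least $j\ge2$ with $|\tau|X^{-j}\le X^{-1/2}$ we have $j\ll_r1$ and $|\tau|X^{-j}\ge X^{-3/2}$.
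By partial summation and van der Corput's $j$-th derivative test \cite[Theorems~5.9, 5.11 and 5.13]{titchmarsh}, the sum is
\[
 \ll X\big(|\tau|X^{-j}\big)^{\frac1{2^j-2}}+X^{1-2^{2-j}}\big(|\tau|X^{-j}\big)^{-\frac1{2^j-2}}.
\]
Both terms save a power of $X$, since $2^{2-j}(2^j-2)\geq 2>\frac32$.
This proves \eqref{eq:Delta}.

Let $r_1$ be the least integer with $M^{r_1}\ge T$, and let $r_2=r-r_1$.
By \eqref{eq:conditions} we have
\[
 M^{r_2}>\frac{M^r}{MT}=\frac J{M^3}\ge1\qquad\text{and}\qquad M^{r_2}V\ge\frac{JV}{M^3}\ge T.
\]
In \eqref{eq:mellin} write $\ell=\ell_1\ell_2$, using $\alpha_r=\alpha_{r_1}*\alpha_{r_2}$.
Split $\ell_1$ and $\ell_2$ into residue classes modulo $s$, and split $\ell_2$ and $n$ into $O(1)$ dyadic ranges.
After multiplying by the sign of $E$ and summing over $n$, we find from \eqref{eq:Delta} that
\begin{equation}\label{eq:three}
 \sum_n\big|E(\xi\lambda\sqrt n;b,s)\big|\ll\frac{\cL K^2M^{1-\gamma_0}}{S}\int_{-T}^T|\cP_1(\tau)\cP_2(\tau)\cP_3(\tau)|\,d\tau+VM^{-2}.
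\end{equation}
Here $\cP_1$, $\cP_2$, $\cP_3$ are certain sums of $\ell_1^{i\tau}$, $\ell_2^{i\tau}$, $n^{-i\tau/2}$ with bounded coefficients, taken over $\ell_1\asymp M^{r_1}$, $\ell_2\asymp M^{r_2}$, $n\asymp V$.

Since $M^{r_1}\ge T$, the mean value theorem for Dirichlet polynomials gives $\int_{-T}^T|\cP_1|^2\ll M^{2r_1}$.
By \cite[Lemma~7.1]{IK} we also have
\[
 \int_{-T}^T|\cP_2\cP_3|^2\ll T\cdot\#\Big\{(\ell_2,\ell_2',n,n'):\ \frac{\ell_2}{\ell_2'}-\pfrac n{n'}^{\frac12}\ll\frac1T\Big\}.
\]
We now use \cite[Lemma~1]{FI}.
It states that for fixed nonzero real $\alpha,\beta$, the number of solutions of $|(a/a')^\alpha-(n/n')^\beta|<\eta$ in integers $a,a'\in[X_1,2X_1)$ and $n,n'\in[X_2,2X_2)$ is
\[
 \ll X_1X_2\log(2X_1X_2)+\eta X_1^2X_2^2.
\]
Since $M^{r_2}V\ge T$, it follows that $\int_{-T}^T|\cP_2\cP_3|^2\ll M^{2r_2}V^2\log M$.
By Cauchy--Schwarz, the right-hand side of \eqref{eq:three} is $\ll\cL K^2M^{-\gamma_0}V\log M$.
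The lemma follows with $\gamma=\gamma_0/6$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:theta}]
Let $y=\lambda\sqrt n$.
By Cauchy--Schwarz we have
\[
 \Theta(y)^2\ll\frac1{K^2}\sum_{t,t'=1}^K\Theta_{t,t'}(y),\qquad\Theta_{t,t'}(y)=\frac1{LJ}\sum_{|q-y|\le CL}\ \sum_{|j|\le CJ}u(q+tj)\,u(q+t'j).
\]
The terms with $t=t'$ contribute $O(\cL^2/K)$.

Suppose that $s=|t-t'|\neq0$.
Fix $q'=q+t'j$, which satisfies $|q'-y|\le2CL$.
As $j$ varies, $q+tj=q'+(t-t')j$ runs over the integers congruent to $q'$ modulo $s$ in an interval $I\subseteq[q'-CKJ,q'+CKJ]$.
Since $\int_0^\infty U\psi(U\log(q/z))\,dz/z=1$ and $S/U=J/K$, we have
\[
 \sum_{\substack{q\in I\\ q\equiv q'\,(s)}}u(q)=\int_IE(z;q',s)\,dz+O\pfrac{\cL J}K.
\]
Summing over $q'$ gives
\[
 \Theta_{t,t'}(y)\ll\frac{\cL^2}K+\frac{\cL K}{L}\sum_{b\bmod s}\int_{|z-y|\le3CL}|E(z;b,s)|\,dz.
\]
Substitute $z=\xi y$, where $\xi-1\ll L/S$, then sum over $n$ and apply Lemma~\ref{lem:E}.
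We find that $\sum_n|\Theta_{t,t'}(\lambda\sqrt n)|\ll\cL^2V/K$.
Thus $\sum_n\Theta(\lambda\sqrt n)^2\ll\cL^2V/K$, and the proposition follows by Cauchy--Schwarz.
\end{proof}

\section{Proof of Theorem~\ref{thm:classes}}\label{sec:proof}

We will cut the sum into pieces with about $\cA$ lattice points each.
Each piece will be covered by lines that contain about $N$ points and have modulus about $S$.
The parameters are
\begin{gather*}
 Z=x/H,\qquad N=x^{\ep/4},\qquad R=\big(2x|D|^{-\frac12}\big)^{\frac12},\qquad\cA=R^2Z^{-\frac32},\\
 L=\cA/N,\qquad J=\cA/N^2,\qquad S=LZ,\qquad V=H/N^2,\qquad\lambda=S/\sqrt V=R^2x^{-\frac12}.
\end{gather*}
By \eqref{eq:range2} we have
\begin{equation}\label{eq:sizes}
 Z\ge N^4,\qquad\cA=\frac{2H^{3/2}}{(x|D|)^{1/2}}\ge N^6,\qquad\frac{VJ^2}S=\frac{2H^{7/2}}{x^{3/2}|D|^{1/2}N^5}\ge N^9.
\end{equation}
In particular $N^9\le S\le x$.
Let $r=\lceil12/\ep\rceil$ and $M=S^{1/(r+1)}$.
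Then $M^3\le N$, and $M$ exceeds a fixed positive power of $x$.
So \eqref{eq:conditions} holds for any sufficiently large constant $C$, and we take $w$, $u$, $K$, and $\Theta$ as in Section~\ref{sec:factorable}.

We first move all of the pieces into the same position.
For $P=(P_1,P_2)\in\R^2$ let
\[
 Q_0(P)=xR^{-2}\big(P_1^2\pm P_2^2\big),\qquad\|P\|=R^{-1}\max\big(Z|P_1|,Z^{\frac12}|P_2|\big),
\]
where the sign is chosen so that $Q_0$ has discriminant $D$.
Let $\sigma_\phi\in\SL_2(\R)$ be the rotation, ordinary or hyperbolic, that preserves $Q_0$ and sends $(1,0)$ to $(\cos\phi,\sin\phi)$ or $(\cosh\phi,\sinh\phi)$.

For each $Q\in\cQ$, a linear map of determinant one identifies $(\Z^2,Q)$ with $(\Lambda_Q,Q_0)$ for some unimodular lattice $\Lambda_Q$.
The group $\Gamma_Q$ becomes the group generated by $-1$ and $\sigma_{\phi_Q}$.
Here $\phi_Q=2\pi/|\Gamma_Q|$ if $D<0$, and $\phi_Q\ge\log\frac{3+\sqrt5}2$ if $D>0$.
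The sector of angles $[0,\phi_Q)$ is a fundamental domain for $\Gamma_Q$ on the set where $Q_0>0$.
Cut it into equal sectors whose angle $\phi$ lies in $[\frac12Z^{-1/2},Z^{-1/2}]$, and apply $\sigma_{-j\phi}$ to the $j$-th one.

Let $\cF$ be the family, indexed by the pairs $(Q,j)$, of the resulting lattices $\Lambda=\sigma_{-j\phi}\Lambda_Q$.
Each comes with a region
\[
 \Omega_\Lambda=\big\{P=z\,\sigma_{\phi'}(1,0):\ z>0,\ 0\le\phi'<\phi,\ x<Q_0(P)\le x+H\big\}.
\]
This region is the difference of two convex subsets of the box $\|P-(R,0)\|\le2$.
Let $\cB_\Lambda$ be the set of points of $\Lambda$ in that box.
The function $g$ and Lemma~\ref{lem:line} carry over to $(\Lambda,Q_0)$.
Put $G(P)=g(P)\,e(F(Q_0(P)))$ for $P\in\Lambda\cap\Omega_\Lambda$, and $G(P)=0$ otherwise.
It suffices to show that
\begin{equation}\label{eq:goal}
 \sum_{\Lambda\in\cF}\Big|\sum_{P\in\cB_\Lambda}G(P)\Big|\ll Hx^{-\delta}.
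\end{equation}

\begin{lemma}\label{lem:short}
Let $0<\beta\le1$ and $n\ge1$.
The number of pairs $(\Lambda,v)$ with $\Lambda\in\cF$, $v\in\Lambda$, $\|v\|\le\beta$, and $|Q_0(v)|=n$ is
$O\big(\varrho(n)(\beta^2H/n)^{1/2}\big)$.
The total number of pairs with $0<\|v\|\le\beta$ is $\lessapprox\beta^2H$.
\end{lemma}

\begin{proof}
If $\|v\|\le\beta$ then $|Q_0(v)|\le2\beta^2H$, so we may assume that $n\le2\beta^2H$.
Fix one of the $\varrho(n)$ orbits $\Gamma_Qv_0\subseteq\Lambda_Q$.
The pairs arising from it are parametrized by $v=\pm\sigma_{j\phi}v_0$ with $j\in\Z$, where $j\phi$ is taken modulo $2\pi$ if $D<0$.
Up to sign, the first coordinate of $v$ is $R(n/x)^{1/2}$ times the $\sin$, $\sinh$, or $\cosh$ of $j\phi-\phi_0$, for some $\phi_0$.
So the condition $|v_1|\le\beta R/Z$ confines $j\phi$ to $O(1)$ intervals of length $O(\beta(x/n)^{1/2}/Z)$.
Since $\phi\asymp Z^{-1/2}$, this leaves $O(1+(\beta^2H/n)^{1/2})$ values of $j$, which proves the first claim.

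As $D$ is not a square, $Q_0(v)$ is a nonzero integer for every nonzero $v\in\Lambda$.
The second claim follows by summing over $n\le2\beta^2H$ and using \eqref{eq:varrho}.
\end{proof}

Next we discard the lattices that are too skew.
Let $\beta_\Lambda$ be the least norm of a nonzero vector of $\Lambda$.
The unit ball of $\|\cdot\|$ has area $4\cA$, so $\beta_\Lambda\le\cA^{-1/2}$ by Minkowski's theorem.
Thus Lemma~\ref{lem:short} gives
\begin{equation}\label{eq:family}
 |\cF|\lessapprox H/\cA.
\end{equation}
If $\mathcal C$ is a convex set of diameter $O(\beta)$ for $\|\cdot\|$, then slicing it parallel to a shortest vector of $\Lambda$ gives the standard estimate
\begin{equation}\label{eq:count}
 \#(\Lambda\cap\mathcal C)=\operatorname{area}(\mathcal C)+O(1+\beta/\beta_\Lambda).
\end{equation}
Call $\Lambda$ \emph{skew} if $\beta_\Lambda\le\cA^{-2/3}$.
There are $\lessapprox\beta^2H$ lattices with $\beta/2<\beta_\Lambda\le\beta$, and each of them has $|\cB_\Lambda|\ll\cA+1/\beta$.
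Summing over dyadic $\beta\le\cA^{-2/3}$, we obtain
\begin{equation}\label{eq:skew}
 \sum_{\Lambda\text{ skew}}\big(\cA+|\cB_\Lambda|\big)\lessapprox H\cA^{-\frac13}\le HN^{-2}.
\end{equation}
From now on we consider only lattices that are not skew.
For these $|\cB_\Lambda|\ll\cA$.

We now choose the directions of our lines.
Let $\cV_\Lambda$ be the set of primitive vectors $v\in\Lambda$ with
\[
 |v_1|\le\frac R{NZ},\qquad\frac R{2N\sqrt Z}\le v_2\le\frac R{N\sqrt Z}.
\]
This rectangle has area $J$, and $\frac1{2N}\le\|v\|\le\frac1N$ on it.
By M\"obius inversion and \eqref{eq:count},
\[
 |\cV_\Lambda|=\sum_{\ell\le1/(N\beta_\Lambda)}\mu(\ell)\Big(\frac J{\ell^2}+O\Big(\frac1{\ell N\beta_\Lambda}\Big)\Big)\asymp J,
\]
because \eqref{eq:sizes} gives $N^2\le1/(N\beta_\Lambda)\le J/N$.

Let $v,v'\in\cV_\Lambda$ and $P\in\cB_\Lambda$, and put $n_v=|Q_0(v)|$.
Directly from the definitions, $n_v=xR^{-2}v_2^2\,(1+O(1/Z))$ and $P\wedge v=Rv_2+O(L)$.
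So if $C$ is large enough, then
\begin{equation}\label{eq:wedge}
 V/C\le n_v\le CV,\qquad\big|P\wedge v-\lambda\sqrt{n_v}\big|\le CL,\qquad|v'\wedge v|\le CJ.
\end{equation}
In particular $P\wedge v\asymp S$.
Two lattice points have the same wedge product with $v$ only if they differ by an integer multiple of $v$.
Hence, for fixed $v$, each value of $P\wedge v$ is taken by $O(N)$ points $P$, and each value of $v'\wedge v$ is taken by $O(1)$ vectors $v'$.

Since $1=w-u$, we can write $\sum_{P}G(P)=\Sigma^w_\Lambda-\Sigma^u_\Lambda$, where
\[
 \Sigma^w_\Lambda=\frac1{|\cV_\Lambda|}\sum_{v\in\cV_\Lambda}\sum_{P\in\cB_\Lambda}G(P)\,w(P\wedge v)
\]
and $\Sigma^u_\Lambda$ is the same expression with $u$ in place of $w$.

We begin with $\Sigma^w_\Lambda$.
Fix $v$ and group the points according to the value $q=P\wedge v$, which lies in an interval of length $O(L)$.
Call $q$ exceptional if $p^2\mid q$ or $p\mid(q,m)$ for some prime $p\in(M,2M]$.
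Only $O(1)$ of these primes divide $m$, since $m\le x^A$.
As $L\ge M^2$, there are $O(L/M)$ exceptional values, and they contribute $\lessapprox\cA/M$.

Suppose that $q$ is not exceptional and that $w(q)\neq0$.
Then the factors in \eqref{eq:factor} are pairwise coprime, and $p_1\nmid m$.
The points of $\Lambda\cap\Omega_\Lambda$ with $P\wedge v=q$ are $P=qv^*+tv$, where $t$ runs over at most two intervals of length $O(N)$.
At these points $B(P,v)\ll x$ and
\[
 \frac1{Q_0(P)}=\sum_{0\le j<j_0}\frac{(x-Q_0(P))^j}{x^{j+1}}+O\big(x^{-1}Z^{-j_0}\big),\qquad j_0=\lceil(A+1)/\ep\rceil.
\]
Both $B(P,v)$ and $Q_0(P)$ are polynomials in $t$, and $mZ^{-j_0}\le1/x$.
So for $(t,q)=1$, Lemma~\ref{lem:line} gives
\[
 G(P)=e\Big(-\frac{m\bar t}q+F_1(t)\Big)+O(x^{-1}),
\]
where $F_1$ is a real polynomial of degree at most $2k+2j_0$.
By Lemma~\ref{lem:vdc}, the sum of $G(P)$ along the line is $O(NM^{-\gamma_1})$ for some $\gamma_1=\gamma_1(\ep,A,k)\in(0,1)$.
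Thus $\Sigma^w_\Lambda\lessapprox\cA M^{-\gamma_1}$, and \eqref{eq:family} yields
\begin{equation}\label{eq:Sw}
 \sum_\Lambda|\Sigma^w_\Lambda|\lessapprox HM^{-\gamma_1}.
\end{equation}

For $\Sigma^u_\Lambda$ we use only that $|G|\le1$.
By Cauchy--Schwarz, $|\Sigma^u_\Lambda|^2\ll\cA\,\mathcal D_\Lambda$, where
\[
 \mathcal D_\Lambda=\frac1{|\cV_\Lambda|^2}\sum_{v,v'\in\cV_\Lambda}\sum_{P\in\cB_\Lambda}u(P\wedge v')\,u(P\wedge v).
\]
Replace $P$ by $P+tv'$, where $1\le t\le K$.
This leaves $P\wedge v'$ unchanged.
Since $\cB_\Lambda$ consists of $O(L)$ progressions with difference $v'$, the range of summation changes by $O(KL)$ points.
Averaging over $t$, we find that
\[
 \mathcal D_\Lambda\lessapprox KL+\frac1{J^2}\sum_{v,v'\in\cV_\Lambda}\sum_{P\in\cB_\Lambda}\Bigg|\frac1K\sum_{t=1}^Ku\big(P\wedge v+t\,(v'\wedge v)\big)\Bigg|.
\]
By \eqref{eq:wedge} and the multiplicity bounds that follow it,
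\[
 \mathcal D_\Lambda\lessapprox KL+N^2\sum_{v\in\cV_\Lambda}\Theta(\lambda\sqrt{n_v}).
\]
Now sum over $\Lambda$, using \eqref{eq:family} and Lemma~\ref{lem:short} with $\beta=1/N$.
This gives
\[
 \sum_\Lambda\mathcal D_\Lambda\lessapprox\frac{HK}N+N^2\sum_{V/C\le n\le CV}\varrho(n)\,\Theta(\lambda\sqrt n).
\]
Insert \eqref{eq:varrho} into the last sum.
By Proposition~\ref{prop:theta}, the terms with $f\le K^{1/6}$ contribute $\lessapprox VK^{-1/6}$.
Since $\Theta\lessapprox1$, each larger $f$ contributes $\lessapprox V/f$.
As $N^2V=H$, we conclude that $\sum_\Lambda\mathcal D_\Lambda\lessapprox HK^{-1/6}$.
Therefore
\begin{equation}\label{eq:Su}
 \sum_\Lambda|\Sigma^u_\Lambda|\ll\big(\cA|\cF|\big)^{\frac12}\Big(\sum_\Lambda\mathcal D_\Lambda\Big)^{\frac12}\lessapprox HK^{-\frac1{12}}.
\end{equation}

Each of $N$, $M$, and $K$ exceeds a fixed positive power of $x$.
So \eqref{eq:skew}, \eqref{eq:Sw}, and \eqref{eq:Su} together give \eqref{eq:goal}, and Theorem~\ref{thm:classes} is proved. \qed

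\begin{proof}[Proof of Corollary~\ref{cor}]
The imaginary part of $z_Q$ lies in $[Y,(1+\eta)Y)$ exactly when $\frac{x}{2(1+\eta)}<a\le\frac x2$.
We subdivide this range as in the proof of Theorem~\ref{thm:weyl} and change notation.
It is then enough to treat a range $x<a\le x+H$ satisfying \eqref{eq:range2}, with an error $O(Hx^{-\delta})$.
The corresponding rectangle has hyperbolic area $2|I|H|D|^{-1/2}$.

The real part of $z_Q$ is $-b/2a$.
By Theorem~\ref{thm:classes} and the Erd\H os--Tur\'an inequality, we may therefore assume that $I=[-\frac12,\frac12)$.
So we must count the primitive lattice points in the regions $\Omega_\Lambda$, whose total area is
\[
 H|D|^{-\frac12}\sum_{Q\in\cQ}\phi_Q=\pi h(D)H|D|^{-\frac12}.
\]
By \eqref{eq:skew}, the skew lattices affect both the count and the area by $\lessapprox HN^{-2}$.

For the other lattices we use M\"obius inversion.
By \eqref{eq:count}, the number of points of $\ell\Lambda$ in $\Omega_\Lambda$ is $\ell^{-2}\operatorname{area}(\Omega_\Lambda)+O(\cA^{2/3})$.
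Hence the terms with $\ell\le N$ give $6/\pi^2$ times the total area, with an error $\lessapprox H/N$.

For the terms with $\ell>N$, note that if $H'\le y$ then $y<\ell^2n\le y+H'$ has $O(H'/N+y^{1/3})$ solutions with $\ell>N$.
To see this, count the values of $n$ for each $\ell\le y^{1/3}$, and otherwise count the values of $\ell$ for each $n$.
By \eqref{eq:varrho}, these terms contribute at most
\[
 \sum_{\ell>N}\ \sum_{x<\ell^2n\le x+H}\varrho(n)\lessapprox\sum_{f^2\mid D}f\Big(\frac H{f^2N}+\Big(\frac x{f^2}\Big)^{\frac13}\Big)\lessapprox\frac HN+x^{\frac13}|D|^{\frac16}\ll\frac HN.
\]
The count is thus $\frac6\pi h(D)H|D|^{-1/2}+O(Hx^{-\delta})$, as required.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:vdc}}\label{sec:appendix}

By the Chinese remainder theorem, the summand (taken to be zero when $(t,q)>1$) is
\[
 f_0(t)f_1(t)\cdots f_r(t)\,e(F(t)).
\]
Here $f_1,\dots,f_r$ are bounded by one and have periods $q_1,\dots,q_r$.
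The remaining factor is $f_0(t)=e(m'\bar t/p)$ for some $m'$ prime to $p$, with $f_0(t)=0$ when $p\mid t$.
Put $s=r+k$, and set $q_i=1$ and $f_i=1$ for $r<i\le s$.

For a function $f$ on $\Z$ write
\[
 \Sigma(f)=\frac1N\sum_{t\in I}f(t),\qquad\Delta_if(t)=f(t+h_iq_i)\overline{f(t+h_i'q_i)},
\]
where $h_i$ and $h_i'$ are variables in $\{1,\dots,p\}$.
Suppose that $|f|\le1$, and that $|\varphi|\le1$ has period $q_i$.
Shifting $t$ by multiples of $q_i$ gives
\[
 \Sigma(f\varphi)=\frac1N\sum_{t\in I}\varphi(t)\,\frac1p\sum_{h_i=1}^pf(t+h_iq_i)+O\pfrac{M^2}N.
\]
Since $N\ge M^3$, it follows from Cauchy--Schwarz that
\[
 |\Sigma(f\varphi)|^2\ll\frac1{p^2}\sum_{h_i,h_i'}|\Sigma(\Delta_if)|+\frac1M.
\]
We apply this for $i=1,\dots,s$ in turn, using Cauchy--Schwarz on the earlier variables at each step.
Differencing preserves periods, so the $i$-th step removes the factor coming from $f_i$.
Since $s>k$, the polynomial phase also disappears.
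We obtain
\begin{equation}\label{eq:differenced}
 \big|\Sigma\big(f_0f_1\cdots f_r\,e(F)\big)\big|^{2^s}\ll\frac1{p^{2s}}\sum_{h_1,h_1',\dots,h_s,h_s'}|\Sigma(\Delta_1\cdots\Delta_sf_0)|+\frac1M.
\end{equation}

The function $\Delta_1\cdots\Delta_sf_0$ is a product of $2^s$ shifts of $f_0$ and $\overline{f_0}$.
As $p\nmid q_i$, any two of the shifts are congruent modulo $p$ for a proportion $1/p$ of the tuples $(h_i,h_i')$.
Such tuples contribute $O(1/p)$ to \eqref{eq:differenced}.
For the other tuples, the product is an additive character modulo $p$ evaluated at a rational function with $2^s$ simple poles.
By Weil's bound for rational functions (see \cite{bombieri}), its sum over a full period is $O_s(\sqrt p)$.
Cutting $I$ into periods gives
\[
 \Sigma(\Delta_1\cdots\Delta_sf_0)\ll p^{-\frac12}+p/N\ll M^{-\frac12}.
\]
So the right-hand side of \eqref{eq:differenced} is $O(M^{-1/2})$, which proves the lemma. \qed

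\begin{thebibliography}{99}

\bibitem{AD-real}
N.~Andersen and W.~Duke, \emph{Modular invariants for real quadratic fields and Kloosterman sums}, Algebra Number Theory \textbf{14} (2020), 1537--1575.

\bibitem{AD}
N.~Andersen and W.~Duke, \emph{Asymptotic distribution of traces of singular moduli}, Discrete Anal. (2022), Paper No.~4.

\bibitem{balog}
A.~Balog, \emph{On the distribution of integers having no large prime factor}, Ast\'erisque \textbf{147--148} (1987), 27--31.

\bibitem{bombieri}
E.~Bombieri, \emph{On exponential sums in finite fields}, Amer. J. Math. \textbf{88} (1966), 71--105.

\bibitem{bykovskii}
V.~A. Bykovskii, \emph{Spectral expansions of certain automorphic functions and their number-theoretic applications}, Zap. Nauchn. Sem. LOMI \textbf{134} (1984), 15--33.

\bibitem{duke88}
W.~Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988), 73--90.

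\bibitem{duke06}
W.~Duke, \emph{Modular functions and the uniform distribution of CM points}, Math. Ann. \textbf{334} (2006), 241--252.

\bibitem{DFI95}
W.~Duke, J.~B. Friedlander, and H.~Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. (2) \textbf{141} (1995), 423--441.

\bibitem{DFI12}
W.~Duke, J.~B. Friedlander, and H.~Iwaniec, \emph{Weyl sums for quadratic roots}, Int. Math. Res. Not. (2012), 2493--2549.

\bibitem{DIT}
W.~Duke, \"O.~Imamo\=glu, and \'A.~T\'oth, \emph{Cycle integrals of the $j$-function and mock modular forms}, Ann. of Math. (2) \textbf{173} (2011), 947--981.

\bibitem{FI}
\'E.~Fouvry and H.~Iwaniec, \emph{Exponential sums with monomials}, J. Number Theory \textbf{33} (1989), 311--333.

\bibitem{GR}
S.~W. Graham and C.~J. Ringrose, \emph{Lower bounds for least quadratic nonresidues}, Analytic number theory (Allerton Park, 1989), Progr. Math., vol.~85, Birkh\"auser, 1990, pp.~269--309.

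\bibitem{GM}
L.~Grimmelt and J.~Merikoski, \emph{On the greatest prime factor and uniform equidistribution of quadratic polynomials}, arXiv:2505.00493.

\bibitem{HB78}
D.~R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. \textbf{47} (1978), 149--170.

\bibitem{HB01}
D.~R. Heath-Brown, \emph{The largest prime factor of $X^3+2$}, Proc. London Math. Soc. (3) \textbf{82} (2001), 554--596.

\bibitem{HB18}
D.~R. Heath-Brown, \emph{The differences between consecutive smooth numbers}, Acta Arith. \textbf{184} (2018), 267--285.

\bibitem{hejhal}
D.~A. Hejhal, \emph{Roots of quadratic congruences and eigenvalues of the non-Euclidean Laplacian}, The Selberg trace formula and related topics, Contemp. Math., vol.~53, Amer. Math. Soc., 1986, pp.~277--339.

\bibitem{hooley63}
C.~Hooley, \emph{On the number of divisors of quadratic polynomials}, Acta Math. \textbf{110} (1963), 97--114.

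\bibitem{hooley64}
C.~Hooley, \emph{On the distribution of the roots of polynomial congruences}, Mathematika \textbf{11} (1964), 39--49.

\bibitem{IK}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ., vol.~53, Amer. Math. Soc., 2004.

\bibitem{IM}
H.~Iwaniec and C.~J. Mozzochi, \emph{On the divisor and circle problems}, J. Number Theory \textbf{29} (1988), 60--93.

\bibitem{jutila}
M.~Jutila, \emph{A variant of the circle method}, Sieve methods, exponential sums, and their applications in number theory (Cardiff, 1995), Cambridge Univ. Press, 1997, pp.~245--254.

\bibitem{kohnen}
W.~Kohnen, \emph{Fourier coefficients of modular forms of half-integral weight}, Math. Ann. \textbf{271} (1985), 237--268.

\bibitem{kuznetsov}
N.~V. Kuznetsov, \emph{The Petersson conjecture for cusp forms of weight zero and the Linnik conjecture. Sums of Kloosterman sums}, Mat. Sb. (N.S.) \textbf{111(153)} (1980), 334--383.

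\bibitem{ST}
P.~Sarnak and J.~Tsimerman, \emph{On Linnik and Selberg's conjecture about sums of Kloosterman sums}, Algebra, arithmetic, and geometry, Vol.~II, Progr. Math., vol.~270, Birkh\"auser, 2009, pp.~619--635.

\bibitem{sono}
K.~Sono, \emph{An improvement of the logarithmic factor in Kuznetsov's bound for sums of Kloosterman sums}, arXiv:2612.43243.

\bibitem{titchmarsh}
E.~C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., revised by D.~R. Heath-Brown, Oxford Univ. Press, 1986.

\bibitem{toth}
\'A.~T\'oth, \emph{Roots of quadratic congruences}, Int. Math. Res. Not. (2000), 719--739.

\end{thebibliography}

\end{document}
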